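\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\mathbf e}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\jz}{\langle\zeta\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\begin{document}
\title[Soliton collisions for wave maps]{Inelasticity of soliton collisions for energy critical wave maps into the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the collision of two solitons is inelastic for wave maps from $\R^{1+2}$ to $\Sp^2$, with no symmetry assumption. The solitons are Lorentz transforms of arbitrary non-constant harmonic maps and have arbitrary distinct speeds. Let $|x|^{-k}$ be the slower of their two tails. Consider a wave map which converges to their sum as $t\to+\infty$ at a mild polynomial rate, and whose $H^2$ norm grows at most polynomially. We show that $k\geq2$, and that an energy of at least $cA^{-2k}(\log A)^{-2}$ stays in the region $|x|>|t|+A$ for all negative times. Such wave maps exist whenever $k\geq2$.

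The proof follows the scheme of Martel and Merle for the 5D critical wave equation: the interaction creates a tail in space, which a channel of energy carries to $t=-\infty$. Here the tail comes from a zero resonance and has a logarithmic factor. We obtain it by duality from the Bogomolny structure of the equation.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
We study the wave maps equation
\begin{equation}\label{wm}
\partial_t^2u-\Delta u=\left(|\nabla u|^2-|\partial_tu|^2\right)u,\qquad u:I\times\R^2\to\Sp^2\subset\R^3 .
\end{equation}
Let $D=(\partial_t,\nabla)$. Throughout, solutions satisfy $Du\in\mathcal C(I,H^1)$. The energy $\frac12\int|Du|^2$ is conserved, and it is invariant under the scaling $u(t/\mu,x/\mu)$.

The stationary solutions of finite energy are the harmonic maps $Q:\R^2\to\Sp^2$. In a stereographic coordinate they are the rational functions of $x_1+ix_2$ or of $x_1-ix_2$, and they minimize the energy in their homotopy class \cite{BP,EL,SU}. We normalize the limit at infinity to be $\e=(0,0,1)$. If $Q$ is not constant, then $|Q(x)-\e|$ behaves like $|x|^{-n}$ for an integer $n\geq1$, which we call the \emph{order} of $Q$. The order is at least $2$ if and only if $Q-\e\in L^2$. For $|\ell|<1$, the map $Q\big(\frac{x_1-\ell t}{\sqrt{1-\ell^2}},x_2\big)$ is a traveling wave, or \emph{soliton}, of \eqref{wm}.
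\smallbreak

Collisions of these solitons have long been studied in physics, mostly through the slow motion approximation, which neglects radiation \cite{Wa1,Le}. An integrable modification of the model has explicit solitons that cross without radiating \cite{Wa2}. For \eqref{wm} itself, collisions are expected to be inelastic. This has been proved for equivariant maps, where the solitons are concentric bubbles at rest. Jendrej and Lawrie \cite{JL1} and Rodriguez \cite{Ro} treated two bubbles. Any number of bubbles is treated in \cite{DKMM} for co-rotational maps, and in \cite[Proposition~1.6]{JL2} for all equivariance classes. Without symmetry, moving solitons appear in the bubbling theory \cite{ST,Gr,DJKM}, but we know of no result on the nature of their collisions.

The closest work concerns the scalar energy critical wave equation in dimension $5$. Martel and Merle \cite{MM2} constructed a two-soliton which radiates as $t\to-\infty$, for all parameters except equal scales with opposite signs. In \cite{MM3} they extended the conclusion to the multi-solitons that converge at the rate $t^{-\frac12-\delta}$.
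\smallbreak

Let $Q_1,Q_2$ be non-constant harmonic maps with limit $\e$ and orders $k_1,k_2$, and let $-1<\ell_1<\ell_2<1$. Set
\[
k=\min(k_1,k_2),\qquad \gamma_j=(1-\ell_j^2)^{-\frac12},\qquad y_j=(\gamma_j(x_1-\ell_jt),x_2),\qquad \bQ=Q_1(y_1)+Q_2(y_2)-\e .
\]
Any two distinct velocities take this collinear form in a suitable Lorentz frame. The degrees, sizes and positions of the solitons, hence also the impact parameter, are contained in $Q_1$ and $Q_2$. We call a solution $u$ on some interval $[T,+\infty)$ a \emph{two-soliton} if, for some $\delta>0$ and $K>0$,
\begin{equation}\label{hyp}
\|u-\bQ\|_{L^2}\lesssim t^{-\delta},\qquad \|D(u-\bQ)\|_{L^2}\lesssim t^{-\frac12-2\delta},\qquad \|Du\|_{H^1}\lesssim t^K .
\end{equation}

\begin{theorem}\label{th1}
Let $u$ be a two-soliton. Then the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{Order of the solitons.} $k\geq2$.
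\item \emph{Dispersion as $t\to-\infty$.} There is $c>0$ such that, for all large $A$,
\begin{equation}\label{disp}
\inf_{t\leq0}\|Du(t)\|_{L^2(|x|>|t|+A)}\geq c\,\frac{A^{-k}}{\log A}.
\end{equation}
\end{enumerate}
\end{theorem}

The solution may blow up backward in time. However, for large $A$ it has a unique extension to the region $|x|>|t|+A$, $t\leq 0$, and \eqref{disp} refers to this extension (see \S\ref{s:cut}). The energy of a finite sum of solitons in this region tends to zero as $t\to-\infty$. Hence \emph{a two-soliton is never a multi-soliton as $t\to-\infty$}, whatever the number, profiles and speeds of the incoming solitons. In contrast with \cite{MM2}, no choice of parameters is excluded. The proof also bounds the norm in \eqref{disp} from above by $CA^{-k}$, so the exponent is sharp.

The same estimates show that part (ii) is not empty for any admissible pair of profiles.

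\begin{theorem}\label{th2}
If $k\geq2$, there exists a two-soliton $u$ such that
\[
\|u-\bQ\|_{L^2}+\|D(u-\bQ)\|_{L^2}\lesssim t^{1-k},\qquad \|Du\|_{H^1}\lesssim1 .
\]
\end{theorem}

We do not treat solutions that converge more slowly than \eqref{hyp}, nor solitons whose scales drift without limit. By Theorem~\ref{th1}(i), the collision of solitons of order one can only be studied outside the class \eqref{hyp}.

\subsection{Outline of the proof}
The overall plan is that of \cite{MM2}. One builds a refined approximate solution, finds the tail that the interaction leaves far from the solitons, and transports this tail to negative times outside a light cone.
\smallbreak

First, we construct a \emph{refined approximate solution}. In a stereographic coordinate, each soliton is a holomorphic function of its own variable $\zeta_j$. It is forced by the antiholomorphic part $E_j\bar\zeta_j$ of the tail of the other soliton, where $E_j=O(t^{-k-1})$. We remove this part near the core by a logarithmic cut-off, which gains a factor $(\log t)^{1/2}$ on the error. We then use the localized energy of \cite{MM1,MM2}. It needs no modulation here, because harmonic maps are minimizers (Lemma~\ref{le:coer}).
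\smallbreak

Second, we find the \emph{asymptotics of the dipole moments}. The linearized operator has a zero resonance with tail $1/\zeta_j$. Its inertia diverges logarithmically, a fact known from \cite{Wa1} and central to the co-rotational blow-up analysis of \cite{RR}. We prove a weak form of the law
\[
\ddot a_j\log t\sim 2E_j
\]
for the coefficient $a_j$ of $1/\zeta_j$ in the solution. The tool is an exact identity whose error is quadratic in the Bogomolny defect (Lemma~\ref{le:id}). For $k=1$, this law contradicts \eqref{hyp}.
\smallbreak

Third, we \emph{propagate the dispersion}, in the spirit of the channels of energy of \cite{DKM}. The radial estimate in odd dimension used in \cite{MM2} is not available. Instead, we pair the solution with a superposition of plane waves, as in the translation representation of \cite{LP}. The two dipoles contribute with different Doppler factors, so they cannot cancel.

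\subsection{Notation}
We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, $\Box=\partial_t^2-\Delta$, $\jz=(1+|\zeta|^2)^{1/2}$ and $L=L(t)=(\log t)^{1/2}$. Let
\[
\Gamma(f,g)=\nabla f\cdot\nabla g-\partial_tf\,\partial_tg,\qquad \Gamma_u=\Gamma(u,u).
\]
This form is bilinear over $\mathbb C$, and it is summed over the components for maps into $\R^3$. We fix a smooth non-increasing function $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

The stereographic coordinate of $u$ is $w=(u^1+iu^2)/(1+u^3)$. There are signs $\iota_j$ and rational functions $R_j$ such that $Q_j(y_j)$ has coordinate $R_j(\zeta_j)$, where
\[
\zeta_j=\gamma_j(x_1-\ell_jt)+i\iota_jx_2,\qquad R_j(\zeta)=c_j\zeta^{-k_j}+O(|\zeta|^{-k_j-1}),\qquad c_j\neq0 .
\]
We abbreviate these functions of $(t,x)$ by $Q_j$ and $R_j$. The \emph{frame $j$} has coordinates $s_j=\gamma_j(t-\ell_jx_1)$ and $\zeta_j$. When $j$ is fixed we drop it, we write $\partial=\partial_\zeta$ and $\db=\partial_{\bar\zeta}$, and we denote the other index by $j'$. Then
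\[
dt\,dx=ds\,dy,\qquad \Box=\partial_s^2-4\partial\db,\qquad \Gamma(f,g)=2(\partial f\,\db g+\db f\,\partial g)-\partial_sf\,\partial_sg .
\]
The line $x_1=\frac12(\ell_1+\ell_2)t$ bounds two half-planes $\Pi_1$ and $\Pi_2$, where $\Pi_j$ contains the soliton $j$. We fix $r_0$ such that $|R_j(\zeta)|\leq\frac14$ for $|\zeta|\geq r_0$, and we set
\[
\theta_j=\chi_0(|\zeta_j|/r_0),\qquad \cO=\{|\zeta_1|\geq r_0,\ |\zeta_2|\geq r_0\},\qquad \cO_c=\{|\zeta_1|\geq ct,\ |\zeta_2|\geq ct\}.
\]

\section{Preliminaries}
\subsection{Identities in the frame of a soliton}
Let $\lambda(w)=(1+|w|^2)^{-2}$, so that $|du|^2=4\lambda|dw|^2$. Equation \eqref{wm} becomes
\begin{equation}\label{eqw}
\Box w+\frac{2\bar w}{1+|w|^2}\Gamma(w,w)=0,
\end{equation}
and $1/w$ solves the same equation. In the frame $j$, define the \emph{Bogomolny defect}
\[
\beta_j=\lambda^{\frac12}\left(|\partial_sw|+|\db w|\right).
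\]
It is unchanged if $w$ is replaced by $1/w$, and it vanishes for the soliton $Q_j$.

\begin{lemma}\label{le:id}
Let $u$ be a solution, and let $V=1$ or $V=w$. For any bounded and compactly supported $\psi\in H^1(I\times\R^2)$,
\begin{equation}\label{id}
\left|\iint\lambda\bar V\left(\partial_sw\,\partial_s\psi-4\,\db w\,\partial\psi\right)\right|\lesssim\iint|\psi|\,\beta_j^2 .
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{eqw} reads $\lambda\Box w+(\partial_w\lambda)\big((\partial_sw)^2-4\partial w\,\db w\big)=0$. Since $V$ is holomorphic in $w$, it follows that
\[
\partial_s(\lambda\bar V\partial_sw)-4\partial(\lambda\bar V\db w)=\partial_{\bar w}(\lambda\bar V)\left(|\partial_sw|^2-4|\db w|^2\right).
\]
Moreover, $|\partial_{\bar w}(\lambda\bar V)|\leq\lambda$. In the chart $z=1/w$, the form $\lambda\bar V\,dw$ equals $-\lambda(z)\bar z^2dz$ or $-\lambda(z)\bar z\,dz$. Thus the same computation holds across the poles of $w$.
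\end{proof}

\subsection{Energy near a harmonic map}
Let $Q$ be $Q_1$ or $Q_2$, seen as a function of $y\in\R^2$. For $v:\R^2\to\Sp^2$, let $b(v)=\partial_1v+\kappa\,v\times\partial_2v$, where the sign $\kappa$ is chosen so that $b(Q)=0$. If $w$ is the coordinate of $v$, then $|b(v)|=4\lambda^{1/2}|\db w|$. A direct computation gives
\begin{equation}\label{Hsys}
\Delta v+2\kappa\,\partial_1v\times\partial_2v=\partial_1b(v)-\kappa\,\partial_2(v\times b(v)).
\end{equation}
Suppose that $v$ has finite energy and that $\xi=v-Q$ is uniformly small. Then $v$ and $Q$ have the same degree. Using $-\Delta Q=|\nabla Q|^2Q$ and $2Q\cdot\xi=-|\xi|^2$, we obtain the Bogomolny identity in the form
\begin{equation}\label{bog}
\int|b(v)|^2=\int|\nabla v|^2-\int|\nabla Q|^2=\int\left(|\nabla\xi|^2-|\nabla Q|^2|\xi|^2\right).
\end{equation}
Let $\cJ_\rho(\xi)$ denote the last integral restricted to the disc $B_\rho=\{|y|<\rho\}$.

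\begin{lemma}[Localized lower bound]\label{le:coer}
Let $0<\delta\leq\frac14$ and let $\rho$ be large. If $Q+\xi\in H^2(B_\rho,\Sp^2)$ and $\|\xi\|_{L^\infty}\leq\rho^{-\frac12-\delta}$, then
\[
\cJ_\rho(\xi)\geq-\frac{C}{\rho^2\log\rho}\|\xi\|_{H^1(B_\rho)}^2 .
\]
\end{lemma}
\begin{proof}
A prime denotes the first two components of a vector. Fix $r\in[\rho^{1-\delta},\rho/2]$. Let $\xi_n$ be the Fourier coefficients of $\xi'$ on the circle $|y|=r$, and set
\[
\mathsf m=2\pi\sum|\xi_n|^2,\qquad \mathsf d=2\pi\sum|n||\xi_n|^2 .
\]
Let $H$ be the bounded harmonic extension of $\xi'$ to $|y|>r$. Then $|H|\leq\|\xi\|_{L^\infty}$ and $\int_{|y|>r}|\nabla H|^2=\mathsf d$. Define $\tilde v=Q+\xi$ in $B_r$. Outside $B_r$, let $\tilde v$ be the point of the upper hemisphere with $\tilde v'=Q'+H$. There,
\[
|\nabla(\tilde v^3-Q^3)|\lesssim(|y|^{-1}+|H|)|\nabla H|+|y|^{-2}|H| .
\]
Since $r^{-2}\leq\rho^{-1-2\delta}$, the identity \eqref{bog} for $\tilde v$ gives
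\[
\cJ_r(\xi)\geq-\mathsf d-C\rho^{-1-2\delta}\mathsf d-Cr^{-2}\mathsf m .
\]
On the annulus $r<|y|<\rho$, we minimize the Dirichlet integral mode by mode, with a free boundary condition at $|y|=\rho$. This yields
\[
\int_{r<|y|<\rho}|\nabla\xi|^2\geq2\pi\sum|n|\frac{1-(r/\rho)^{2|n|}}{1+(r/\rho)^{2|n|}}|\xi_n|^2\geq\mathsf d-2\frac{r^2}{\rho^2}\mathsf m .
\]
On the same annulus, $|\nabla Q|^2\lesssim r^{-4}\leq\rho^{-3}$. Adding these estimates,
\[
\cJ_\rho(\xi)\geq-C\left(\rho^{-2}r^2\mathsf m+\rho^{-1-2\delta}\mathsf d+\rho^{-3}\|\xi\|_{L^2}^2\right).
\]
We average in $r$ with respect to $dr/r$, whose total mass is $\delta\log\rho-\log2$. The result follows from $\int r^2\mathsf m\,\frac{dr}r\leq\|\xi\|_{L^2}^2$ and $\int\mathsf d\,\frac{dr}r\leq\rho^{\delta-1}\|\xi\|_{L^2}\|\nabla\xi\|_{L^2}$.
\end{proof}

\subsection{On the Cauchy problem}
We use the classical $H^2$ theory \cite{SS,St}. Data with $Du\in H^1$ have a unique solution, which continues as long as $\|Du\|_{H^1}$ stays bounded and which is smooth if the data are. Uniqueness holds among solutions with $Du\in L^\infty_{\rm loc}H^1$, also in domains of dependence, and the local energy inequality holds on light cones. We also need the small data theory in Besov spaces.

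\begin{proposition}[\cite{Ta}, see also \cite{CH}]\label{pr:small}
Let $(w_0,w_1)\in H^2\times H^1$ have a sufficiently small norm $\epsilon$ in $\dot B^1_{2,1}\times\dot B^0_{2,1}$. Then the corresponding solution of \eqref{eqw} is global and $|w|\leq1$. If $w_{\rm L}$ is the free wave with the same data, then $\sup_t\|D(w-w_{\rm L})(t)\|\lesssim\epsilon^3$.
\end{proposition}
The last bound is the one given by the contraction argument. Indeed, the solution is constructed in a Banach algebra $S$ which controls $\|w\|_{L^\infty}$ and $\sup_t\|Dw\|$, and in which $\|\Box^{-1}(f_1\Gamma(f_2,f_3))\|_S\lesssim\prod\|f_i\|_S$; see \cite[\S2.3]{CH}.

\section{Refined approximate solution}
\subsection{Main interaction terms}
Let $G_j(s_j,\zeta_j)=R_{j'}(\zeta_{j'})$ be the field of the other soliton, seen in the frame $j$. Away from their poles, $R_j$ and $G_j$ satisfy both $\Box f=0$ and $\Gamma(f,f)=0$. Thus, for $w=R_1+R_2$, the left-hand side of \eqref{eqw} equals $\frac{8\bar w}{1+|w|^2}\,\partial R_j\,\db G_j$. Its size near the soliton $j$ is governed by
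\[
E_j(s)=\db G_j(s,0).
\]
We have
\[
\zeta_{j'}=\gamma_1\gamma_2\big((\ell_j-\ell_{j'})s_j+(1-\ell_1\ell_2)\operatorname{Re}\zeta_j\big)+i\iota_1\iota_2\operatorname{Im}\zeta_j .
\]
Hence $\db\zeta_{j'}=\frac12\big(\gamma_1\gamma_2(1-\ell_1\ell_2)-\iota_1\iota_2\big)$. This is positive, because $\gamma_1\gamma_2(1-\ell_1\ell_2)>1$. Consequently,
\begin{equation}\label{E}
E_j(s)=e_js^{-k-1}+O(s^{-k-2}),\qquad\text{with $e_j\neq0$ if and only if $k_{j'}=k$.}
\end{equation}
In particular, $(e_1,e_2)\neq(0,0)$.

\subsection{The approximate solution $U$}
Let $\vartheta_j=\chi_0(|\zeta_j|/(\sigma_0s_j))$ for $s_j>0$, and $\vartheta_j=0$ otherwise. We take $\sigma_0$ so small that $\vartheta_j$ is supported in the interior of $\Pi_j$ and $s_j\approx t$ on its support. Set
\[
g=\sum_j\vartheta_jG_j(s_j,0),\qquad \phi_j=\vartheta_jE_j(s_j)\,\bar\zeta_j\,\frac{\log(s_j/\langle\zeta_j\rangle)}{\log s_j},
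\]
\[
\widetilde W=R_1+R_2-\phi_1-\phi_2-g,\qquad W=\frac{\widetilde W+g}{1-\bar g\widetilde W}.
\]
Let $\widetilde U$ and $U$ be the maps into $\Sp^2$ with coordinates $\widetilde W$ and $W$. They are smooth for $t$ large. The map $z\mapsto(z+g)/(1-\bar gz)$ is a rotation $\mathcal R=\mathcal R(g)$ of the sphere, so that $U=\mathcal R\widetilde U$. Let $F=\Box U-\Gamma_UU$.

\begin{lemma}\label{le:U}
For $t$ large, the derivatives of $U$ are bounded and the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{Error.} $\|F\|\lesssim t^{-k-1}L^{-1}$ and $\|\nabla F\|\lesssim t^{-k-1}$.
\item \emph{Size.} For $c>0$ and $n\geq1$, we have $|D^nU|\lesssim_c(t+|x|)^{-k-n}$ on $\cO_c$. Moreover,
\[
\|U-\bQ\|+\|W-R_1-R_2\|_{L^2(\cO)}\lesssim t^{1-k}L^{-2},
\]
\[
\|U-\bQ\|_{L^\infty}+\|W-R_1-R_2\|_{L^\infty(\cO)}+\|D(U-\bQ)\|_{H^1}\lesssim t^{-k}.
\]
\item \emph{Local rotations.} On $\Pi_j$ there is a smooth map $\cS_j$ into $SO(3)$, with bounded derivatives, such that
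\[
\cS_jU=Q_j,\qquad |\cS_j-\mathrm{Id}|\lesssim t^{-k},\qquad |D\cS_j|+\left|\Gamma_U-|\nabla Q_j|^2(y_j)\right|\lesssim t^{-k-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We work on $\Pi_j$ in the frame $j$. Set $q=G-\phi$ and $p=q-g$, so that
\begin{equation}\label{Wloc}
\widetilde W=R+p,\qquad W=\frac{R+q}{1-\bar g(R+q-g)}.
\end{equation}

\textbf{Elementary bounds.} We have $|D^nG|+|D^ng|\lesssim(t+|x|)^{-k-n}$. The function $\phi$ is supported in $|\zeta|\lesssim t$. Differentiating its expression gives
\[
|D^n\phi|\lesssim t^{-k-1}\jz^{1-n},\qquad |\phi|\lesssim t^{-k}L^{-2},\qquad |\Box\phi|\lesssim t^{-k-1}L^{-2}\jz^{-1}.
\]
In the cone $|\zeta|\leq\sigma_0s$, we have $g=G(s,0)$ and
\[
\db q=(\db G-E)+\frac{E}{\log s}\,\db\big(\bar\zeta\log\jz\big).
\]
Outside this cone, $|\zeta|\gtrsim t$. Hence, on all of $\Pi_j$,
\begin{equation}\label{dbq}
|\db q|+|\db g|+|\partial g|\lesssim t^{-k-1}L^{-2}\log(1+\jz),
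\end{equation}
\begin{equation}\label{p}
|p|+t|\partial_sp|\lesssim t^{-k-1}\min(\jz,t),\qquad |Dp|+t|D\partial_sp|\lesssim t^{-k-1}.
\end{equation}

\textbf{Proof of (i).} Where $|R|\leq2$, formula \eqref{Wloc} gives $W$ as a holomorphic function of $(R,q,g,\bar g)$. Where $|R|\geq1$, it gives $1/W$ as a holomorphic function of $(1/R,q,g,\bar g)$. Let $\mathsf r$ stand for $R$ or $1/R$ accordingly. Then
\[
\Box\mathsf r=\Gamma(\mathsf r,\mathsf r)=0,\qquad \Gamma(\mathsf r,f)=2\,\partial\mathsf r\,\db f,\qquad |\partial\mathsf r|\lesssim\jz^{-2}.
\]
Since $W=0$ when $R=q=0$, the derivatives with respect to $g$ and $\bar g$ are $O(\jz^{-1})$. We insert these facts in \eqref{eqw} by the chain rule and use $\Box G=0$. This gives
\[
|F|\lesssim|\Box\phi|+\jz^{-1}|\Box g|+\jz^{-2}\left(|\db q|+|\db g|+|\partial g|\right)+|Dq|^2+|Dg|^2 .
\]
The first term has $L^2$ norm $O(t^{-k-1}L^{-1})$, and the second $O(t^{-k-2}L)$. The third has norm $O(t^{-k-1}L^{-2})$ by \eqref{dbq}, and the last two $O(t^{-2k-1})$. Differentiating the chain rule expression once gives the bound on $\nabla F$.
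\smallbreak

\textbf{Proof of (ii).} Let $P$ be the point of $\Sp^2$ with coordinate $q$. Then $|P-Q_{j'}|\lesssim|\phi|$, and $U-Q_j-P+\e$ is a smooth function of $(Q_j,q,g)$. This function vanishes when $q=g=0$, when $(Q_j,g)=(\e,0)$, and when $(Q_j,q)=(\e,0)$. Therefore
\[
|U-\bQ|\lesssim|\phi|+(|q|+|g|)\jz^{-1}.
\]
By \eqref{Wloc}, the same bound holds for $W-R_1-R_2$ on $\cO$. The estimates on derivatives follow by differentiating \eqref{Wloc}.
\smallbreak

\textbf{Proof of (iii).} The map $\widetilde U$ is a smooth function of $(Q_j,p)$, equal to $Q_j$ when $p=0$. By \eqref{p},
\[
|\widetilde U-Q_j|\lesssim t^{-k-1}\min(\jz,t),\qquad |D(\widetilde U-Q_j)|\lesssim t^{-k-1}.
\]
Let $\cS_j$ be $\mathcal R^{-1}$ followed by the rotation about $\widetilde U\times Q_j$ that sends $\widetilde U$ to $Q_j$. The bounds on $\cS_j$ follow, since $|DQ_j|\lesssim\jz^{-2}$. The bound on $\Gamma_U$ follows from $U=\cS_j^{-1}Q_j$.
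\end{proof}

\section{Refined estimates and construction of two-solitons}
\subsection{Energy functional}
Fix $0<\delta\leq\frac14$, and let $\sigma>0$ be small. As in \cite{MM1}, let $\chi(t,x_1)$ be the continuous function which equals $\ell_1$ for $x_1\leq(\ell_1+\sigma)t$, equals $\ell_2$ for $x_1\geq(\ell_2-\sigma)t$, and is affine in $x_1/t$ on the strip $\Sigma$ in between. Set
\[
X=\partial_t+\chi\partial_1 .
\]
On $\Pi_j\setminus\Sigma$, we have $X=\gamma_j^{-1}\partial_{s_j}$. The discs $\mathcal B_j=\{|\zeta_j|<\sigma t\}$ do not meet $\Sigma$, and $\cO_\sigma$ is the complement of their union.

\begin{claim}\label{cl:Om}
There is a Lipschitz map $\Omega$ with values in $\R^3$ such that
\[
XU=\Omega\times U,\qquad |\Omega|\lesssim t^{-k-1},\qquad |D\Omega|+|X\Gamma_U|\lesssim t^{-k-2}.
\]
\end{claim}
\begin{proof}
Define $\Omega_0$ by $(X\mathcal R)\mathcal R^{-1}=\Omega_0\times\cdot$, and set $\Omega=\Omega_0+\mathcal R(\widetilde U\times X\widetilde U)$. Then $XU=\Omega\times U$. The bounds for $\Omega_0$ follow from those for $g$. On $\Sigma\subset\cO_\sigma$, the remaining bounds follow from the decay of the derivatives of $U$ and $\widetilde U$ there.

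Off $\Sigma$, the soliton does not depend on $s$. Thus \eqref{p} gives $|X\widetilde U|\lesssim t^{-k-2}\min(\jz,t)$ and $|DX\widetilde U|\lesssim t^{-k-2}$, which bounds $\Omega$ and $D\Omega$. Finally, off $\Sigma$,
\[
X\Gamma_U=2\Gamma(\Omega\times U,U)=O(|D\Omega||DU|).\qedhere
\]
\end{proof}

Let $u$ be a solution such that $\ve=u-U\in L^2$. Then
\begin{equation}\label{eqe}
\Box\ve=\Gamma_U\ve+(\Gamma_u-\Gamma_U)u-F .
\end{equation}
Set $M=\|\ve\|$ and $\|\ve\|_{\mathcal E}^2=M^2+\|D\ve\|^2$. Define
\[
\mathbf h=\tfrac12|D\ve|^2+\chi\,\partial_t\ve\cdot\partial_1\ve=\tfrac12|X\ve|^2+\tfrac12(1-\chi^2)|\partial_1\ve|^2+\tfrac12|\partial_2\ve|^2,
\]
\[
\cH=\int\Big(\mathbf h-\tfrac12\Gamma_U|\ve|^2-\partial_t\ve\cdot(\Omega\times\ve)\Big),\qquad \cN^2=\int_{\cO_\sigma}\mathbf h+\frac12\int_{\mathcal B_1\cup\mathcal B_2}|X\ve|^2 .
\]
Let $\cJ^j=\cJ_{\sigma t}(\cS_j\ve)$, computed with $Q_j$ in the variable $y_j$ at fixed $t$. Let $\eta(t)=L^{-2}+t^{1-k}$.

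\begin{lemma}\label{le:H}
Let $\sigma$ be small enough, depending on $\delta$. There are $T_0$ and $C_1$ such that the following hold whenever $t\geq T_0$ and
\begin{equation}\label{Linf}
\|\ve\|_{L^\infty}\leq t^{-\frac12-\delta}.
\end{equation}
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{Coercivity.} With $\cK=\cH+C_1\eta\,t^{-2}M^2$,
\[
\cN^2+\frac12\sum_j\gamma_j^{-1}|\cJ^j|\leq(1+Ct^{-2})\cK,\qquad \|\ve\|_{\mathcal E}^2\lesssim\cK+M^2 .
\]
\item \emph{Time variation.}
\[
-\frac d{dt}\big(t^{1+\delta}\cH\big)\leq Ct^{\delta}\left(t^{-2k}L^{-2}+\eta\,t^{-2}M^2\right),\qquad -\frac{dM}{dt}\leq\sqrt2\,\cN .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Proof of (i).} On $\mathcal B_j$, we have $(1-\chi^2)|\partial_1\ve|^2+|\partial_2\ve|^2=|\nabla_{y_j}\ve|^2$. By Lemma~\ref{le:U} and Claim~\ref{cl:Om},
\[
\cH=\cN^2+\frac12\sum_j\gamma_j^{-1}\cJ^j+O(t^{-k-1}\|\ve\|_{\mathcal E}^2),\qquad \|\ve\|_{\mathcal E}^2\lesssim\cN^2+\sum_j|\cJ^j|+M^2 .
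\]
The map $Q_j+\cS_j\ve=\cS_ju$ takes values in $\Sp^2$. So Lemma~\ref{le:coer} gives $\cJ^j\geq-Ct^{-2}L^{-2}\|\ve\|_{\mathcal E}^2$. Thus
\[
\cN^2+\frac12\sum_j\gamma_j^{-1}|\cJ^j|\leq\cH+C\eta\,t^{-2}\Big(\cN^2+\sum_j|\cJ^j|+M^2\Big),
\]
and (i) follows for $t$ large.
\smallbreak

\textbf{Proof of (ii).} We multiply \eqref{eqe} by
\[
\mu=X\ve-\Omega\times\ve=Xu-\Omega\times u .
\]
Since $\mu\cdot u=0$, the nonlinear term disappears exactly. This use of orthogonality is borrowed from the uniqueness proofs in \cite{St}. Integration by parts gives
\begin{align*}
\frac{d\cH}{dt}={}&-\frac12\int\partial_1\chi\left(|\partial_t\ve|^2+|\partial_1\ve|^2-|\partial_2\ve|^2\right)+\int\partial_t\chi\;\partial_t\ve\cdot\partial_1\ve-\int F\cdot\mu\\
&-\frac12\int(X\Gamma_U+\Gamma_U\partial_1\chi)|\ve|^2-\int\partial_t\ve\cdot(\partial_t\Omega\times\ve)+\sum_i\int\partial_i\ve\cdot(\partial_i\Omega\times\ve).
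\end{align*}
The second line is $O(t^{-k-2}\|\ve\|_{\mathcal E}^2)$. The derivatives of $\chi$ vanish off $\Sigma$. On $\Sigma$,
\[
\partial_1\chi=\frac{1+O(\sigma)}t,\qquad \partial_t\chi=-\frac{x_1}t\partial_1\chi,\qquad \Big|\frac{x_1}t-\chi\Big|\leq\sigma .
\]
Hence the sum of the first two terms is at least $-(1+C_0\sigma)t^{-1}\int_\Sigma\mathbf h$, where $C_0$ does not depend on $\sigma$. Also $\int_\Sigma\mathbf h\leq\cN^2$. By Lemma~\ref{le:U}(i),
\[
\Big|\int F\cdot\mu\Big|\leq\frac\sigma t\cN^2+Ct^{-2k-1}L^{-2}+Ct^{-k-2}M^2 .
\]
We choose $(C_0+1)\sigma\leq\delta/2$. Using (i), we find
\[
-\frac{d\cH}{dt}\leq\frac{1+\delta}t\cK+Ct^{-2k-1}L^{-2}+Ct^{-k-2}M^2 ,
\]
which is the first estimate. The second follows from $\frac12\frac d{dt}M^2=\int\ve\cdot X\ve+\frac12\int\partial_1\chi|\ve|^2$ and $\partial_1\chi\geq0$.
\end{proof}

\subsection{Energy estimates}
At fixed $t$, and as a function of $y_j\in\R^2$, let
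\[
v_j=\frac{Q_j+\chi_0(|\zeta_j|/(\sigma t))\cS_j\ve}{\left|Q_j+\chi_0(|\zeta_j|/(\sigma t))\cS_j\ve\right|}.
\]
Then $v_j=\cS_ju$ on $\mathcal B_j$.

\begin{proposition}\label{pr:est}
Assume one of the following.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $u$ is a two-soliton.
\item $k\geq2$, $\delta=\frac14$, $u$ satisfies \eqref{Linf} on an interval $[T,S]$ with $T$ large, and $(\ve,\partial_t\ve)(S)=0$.
\end{enumerate}
Then, for $t$ large in case \emph{(a)} and for $t\in[T,S]$ in case \emph{(b)},
\begin{equation}\label{est}
\|\ve\|_{\mathcal E}\lesssim t^{1-k}L^{-1},\qquad \|X\ve\|+\|D\ve\|_{L^2(\cO_\sigma)}+\sum_j\|b(v_j)\|\lesssim t^{-k}L^{-1}.
\end{equation}
In case \emph{(b)}, the constants do not depend on $u$, $T$ and $S$.
\end{proposition}
\begin{proof}
In case (a), set $S=+\infty$ and decrease $\delta$ so that $\delta\leq\frac14$. We use \eqref{hyp}, Lemma~\ref{le:U}(ii), and the inequality $\|f\|_{L^\infty}\lesssim\|f\|^\alpha\|\nabla f\|^{1-2\alpha}\|\nabla^2f\|^\alpha$ with $\alpha>0$ small. They show that \eqref{Linf} holds for $t$ large, and that
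\[
M\lesssim t^{-\delta}+t^{1-k}L^{-2},\qquad |\cH|\lesssim t^{-1-2\delta}.
\]
In both cases, $t^{1+\delta}\cH$ and $M$ tend to $0$ as $t\to S$. Lemma~\ref{le:H}(ii) then gives
\begin{equation}\label{intH}
\cH(t)\leq Ct^{-2k}L^{-2}+Ct^{-1-\delta}\int_t^S\tau^{\delta-2}\eta(\tau)M^2(\tau)\,d\tau .
\end{equation}

If $k=1$, then $M\lesssim L^{-2}$, so that $\cK\lesssim t^{-2}L^{-2}$.

If $k\geq2$, then $\eta\lesssim L^{-2}$. Let $\overline M(t)=\sup_{t\leq\tau<S}\tau^\delta M(\tau)$, which is finite. By \eqref{intH},
\[
\cN^2\lesssim\cK\lesssim L^{-2}\big(t^{-2k}+t^{-2-2\delta}\,\overline M^2\big).
\]
Integrating $-dM/dt\leq\sqrt2\,\cN$, we obtain $\overline M(t)\leq CL^{-1}\big(t^{1+\delta-k}+\overline M(t)\big)$. For $t$ large, the last term is absorbed by the left-hand side.

Thus, for all $k\geq 1$, we have $M\lesssim t^{1-k}L^{-1}$ and $\cK\lesssim t^{-2k}L^{-2}$. By Lemma~\ref{le:H}(i), this proves \eqref{est} except for $b(v_j)$. Finally, \eqref{bog} gives
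\[
\|b(v_j)\|^2\leq\cJ^j+C\int_{\sigma t<|\zeta_j|<2\sigma t}\left(|\nabla\ve|^2+t^{-2}|\ve|^2\right)\lesssim t^{-2k}L^{-2}.\qedhere
\]
\end{proof}

\subsection{The $H^2$ bound and the proof of Theorem~\ref{th2}}
Let $k\geq2$ and $S_n\to+\infty$. Let $u_n$ be the smooth solution with data $(U,\partial_tU)(S_n)$ at time $S_n$, and let $\ve=u_n-U$. Let $T_0$ be large and independent of $n$. Consider an interval $[T,S_n]\subset[T_0,S_n]$ on which $u_n$ exists and
\begin{equation}\label{BS}
\|\ve\|_{L^\infty}\leq t^{-\frac34},\qquad \|\nabla D\ve\|\leq1 .
\end{equation}
By Proposition~\ref{pr:est}, $\|\ve\|_{\mathcal E}\lesssim t^{-1}$. Interpolation then gives $\|\ve\|_{L^\infty}\lesssim t^{-7/8}$, which improves the first bound. To improve the second, let $z=(\ve,D\ve)$.

\begin{claim}\label{cl:dec}
We have $z=z^{\rm a}+z^{\rm b}$, with $\|z^{\rm a}\|_{H^1}\lesssim t^{-1}$ and $\|z^{\rm b}\|\lesssim t^{-2}$.
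\end{claim}
\begin{proof}
Let $\xi_j=v_j-Q_j$. Then $\|\xi_j\|_{H^1}\lesssim t^{-1}$ and $\|\xi_j\|_{H^2}\lesssim1$, so that $\|\nabla\xi_j\|_{L^4}^2\lesssim t^{-1}$. Subtracting \eqref{Hsys} for $v_j$ and for $Q_j$, and using \eqref{est}, we find
\[
(1-\Delta)\xi_j=O_{L^2}(t^{-1})+O_{H^{-1}}(t^{-2}).
\]
So $\nabla\xi_j$ has the required decomposition. By \eqref{est} and Lemma~\ref{le:U}(iii), $\nabla\ve=\sum_j\nabla_x\xi_j+O_{L^2}(t^{-2})$. We conclude with $\partial_t\ve=X\ve-\chi\partial_1\ve$ and $\|\ve\|_{H^1}\lesssim t^{-1}$.
\end{proof}

By \eqref{BS}, $\|z^{\rm b}\|_{H^1}\lesssim1$. The Gagliardo--Nirenberg inequalities then give
\begin{equation}\label{GN}
\|z\|^2+\|z\|_{L^4}^2+\|z\|_{L^6}^3\lesssim t^{-2}.
\end{equation}
Let $\Xi=\Gamma_{u_n}-\Gamma_U=\Gamma(2U+\ve,\ve)$. By \eqref{eqe},
\[
\frac12\frac d{dt}\|\nabla D\ve\|^2=\sum_i\int\big(\partial_i(\Gamma_U\ve-F)+\Xi\,\partial_iu_n\big)\cdot\partial_i\partial_t\ve+\sum_i\int\partial_i\Xi\,(u_n\cdot\partial_i\partial_t\ve).
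\]
Since $|u_n|=|U|=1$,
\[
u_n\cdot\partial_i\partial_t\ve=-\ve\cdot\partial_i\partial_tU-\partial_i\ve\cdot\partial_tU-\partial_iU\cdot\partial_t\ve-\partial_i\ve\cdot\partial_t\ve .
\]
So the integrand consists of terms of three types.
\begin{itemize}
\item The term containing $F$. Its integral is $O(t^{-3})$.
\item Terms bounded by $(|z|^2+|z|^3)(1+|\nabla D\ve|)$. Their integrals are $O(t^{-2})$ by \eqref{GN}.
\item Terms $\mathsf c\,z\,\partial_iD\ve$, where $\mathsf c$ is a polynomial in the derivatives of $U$. For $z^{\rm a}$ we integrate by parts in $x_i$, and for $z^{\rm b}$ we use the Cauchy--Schwarz inequality. Both contributions are $O(t^{-2})$.
\end{itemize}
Integrating from $S_n$ gives $\|\nabla D\ve\|^2\lesssim t^{-1}$.

Thus \eqref{BS} is strictly improved. By continuity, $u_n$ exists on $[T_0,S_n]$ and satisfies \eqref{est} and \eqref{BS} there. A subsequence of $(u_n,\partial_tu_n)$ converges in $H^1_{\rm loc}\times L^2_{\rm loc}$, locally uniformly in time. The limit solves \eqref{wm} on $[T_0,+\infty)$, and it satisfies $\|u-U\|_{\mathcal E}\lesssim t^{1-k}$ and $\|Du\|_{H^1}\lesssim1$. With Lemma~\ref{le:U}(ii), this proves Theorem~\ref{th2}.

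\section{Asymptotics of the dipole moments}\label{s:dip}
From now on, $u$ is any two-soliton, $w$ is its coordinate, and $t$ is large. On $\cO$ the function $w$ is bounded, and we set
\[
f=w-R_1-R_2 .
\]
In Proposition~\ref{pr:est}, $\sigma$ may be taken arbitrarily small. Together with \eqref{Linf} and Lemma~\ref{le:U}(ii), it gives
\begin{equation}\label{f}
\|f\|_{L^2(\cO)}\lesssim t^{1-k}L^{-1},\qquad \|f\|_{L^\infty(\cO)}\lesssim t^{-\frac12},\qquad \|Dw\|_{L^2(\cO_c)}\lesssim_ct^{-k}\quad(c>0).
\end{equation}
Moreover,
\begin{equation}\label{beta}
\beta_j\leq\nu+Ct^{-k-1}\ \text{ on }\Pi_j,\qquad\text{where }\|\nu\|\lesssim t^{-k}L^{-1}.
\end{equation}
Indeed, on $\Pi_j\cap\cO_\sigma$ we have $\beta_j\lesssim|D\ve|+|DU|$. On $\mathcal B_j$, the $y_j$-derivatives at fixed $t$ and at fixed $s_j$ differ by a multiple of $X$. Thus $\beta_j\lesssim|Xu|+|b(v_j)|+|D\cS_j|$ there, and $|Xu|\leq|X\ve|+|\Omega|$.

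In the frame $j$, define the \emph{dipole moment}
\[
a_j(s)=-\frac1\pi\int f\,\db\theta_j\,dy .
\]
If $f$ is holomorphic on the support of $\db\theta_j$, then $a_j$ is the coefficient of $1/\zeta_j$ in its Laurent expansion.

\begin{proposition}\label{pr:dip}
For $j=1,2$ and any $\varphi\in\mathcal C_c^\infty((0,\infty))$,
\[
\lim_{A\to+\infty}A^{k-2}\log A\int\varphi''(s/A)\,a_j(s)\,ds=2e_j\int\varphi(\tau)\tau^{-k-1}d\tau .
\]
\end{proposition}
\begin{proof}
We work in the frame $j$. Let $\varphi_A(s)=\varphi(s/A)$ and $\Theta=\chi_0(|\zeta|/(\sigma_1A))$. For $\sigma_1$ small, the support $\mathcal C$ of $\varphi_A\Theta$ lies in $\Pi_j$, and $t\approx A$ on it. In this proof, $L=(\log A)^{1/2}$ and all integrals are over $\mathcal C$. By \eqref{beta} and the Cauchy--Schwarz inequality,
\begin{equation}\label{b1}
\Big\|\int\beta\jz^{-1}dy\Big\|_{L^2_s}\lesssim A^{\frac12-k},\qquad \big\|\beta\jz^{-\frac12}\big\|_{L^2_{s,y}}\lesssim A^{\frac12-k}L^{-1},\qquad \iint\beta\jz^{-2}\lesssim A^{1-k}L^{-1}.
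\end{equation}

\textbf{A nonlinear version of the resonance.} Let $n=k_j-1$. Define $h$ by the Cauchy transform
\[
h(s,\cdot)=-\frac1{\pi\zeta}*\big(\zeta^nw\,\db\theta\big),\qquad\text{so that}\qquad \db h=-\zeta^nw\,\db\theta .
\]
If $w$ is replaced by $R$, this formula gives $(1-\theta)\zeta^nR$. Since $|w-R|\lesssim A^{-1/2}$ on the support of $\db\theta$,
\begin{equation}\label{h}
h=(1-\theta)\frac{c_j}\zeta+O\big(\jz^{-2}+A^{-\frac12}\jz^{-1}\big).
\end{equation}
Let $B(s)=\|\beta(s)\|_{L^2(|\zeta|\leq4r_0)}$. Then $\|\partial_sh\|_{L^2(|\zeta|\leq4r_0)}\lesssim B$, and $|\partial_sh|\lesssim B|\zeta|^{-1}$ for $|\zeta|\geq4r_0$.

We apply \eqref{id} with $V=w$ and $\psi=\varphi_A\theta\bar\zeta^n$, then with $V=1$ and $\psi=\varphi_A\Theta\bar h$, and we add the results. The terms containing $\partial\theta$ cancel exactly. What remains is
\[
\iint\lambda\,\partial_sw\left(\varphi_A'\,(\theta\bar\zeta^n\bar w+\Theta\bar h)+\varphi_A\Theta\,\partial_s\bar h\right)-4\iint\lambda\,\db w\;\varphi_A\bar h\,\partial\Theta=O\Big(\iint\beta^2\jz^{-1}\Big).
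\]
By \eqref{b1}, the right-hand side is $O(A^{1-2k}L^{-2})$. The term containing $\partial_s\bar h$ is bounded by
\[
C\int B\Big(B+\int\beta\jz^{-1}dy\Big)ds\lesssim A^{1-2k}L^{-1}.
\]
Both are $o(A^{-k})$, even for $k=1$.

In the other terms we use \eqref{h}, the bound $\lambda|w||\partial_sw|\leq\beta$, and $|\lambda-1|\lesssim\jz^{-2}+A^{-1}$ for $|\zeta|\geq r_0$. Since $|\varphi_A'|+|\partial\Theta|\lesssim A^{-1}$, the resulting error is at most
\[
CA^{-1}\iint\beta\big(\jz^{-2}+A^{-\frac12}\jz^{-1}\big)=o(A^{-k}).
\]
Dividing by $\bar c_j$ and setting $Z=(1-\theta)\Theta/\bar\zeta$, we obtain
\begin{equation}\label{res}
\iint\Big(\varphi_A'\,Z\,\partial_sw-4\varphi_A\frac{\partial\Theta}{\bar\zeta}\,\db w\Big)=o(A^{-k}).
\end{equation}

\textbf{Contribution of the other soliton.} We insert $w=R+G+f$ in \eqref{res}. The function $R$ does not contribute. Next, we test $\Box G=0$ against $\varphi_A\Theta/\bar\zeta$, recalling that $\partial(1/\bar\zeta)$ is $\pi$ times the Dirac mass at $0$. This shows that $G$ contributes
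\[
4\pi\int\varphi_AE\,ds+O(A^{-k-1}).
\]
In the terms containing $f$, we integrate by parts. We have $|\db(\partial\Theta/\bar\zeta)|\lesssim A^{-3}$, and $\|f\|_{L^2(\mathcal C\cap\cO)}\lesssim A^{\frac32-k}L^{-1}$ by \eqref{f}. Hence
\begin{equation}\label{res2}
\iint\varphi_A''\,Zf=4\pi\int\varphi_AE\,ds+o(A^{-k}).
\end{equation}

\textbf{The logarithm.} Let $\Theta^\flat=\chi_0(L|\zeta|/A)$ and $Z^\flat=(1-\theta)\Theta^\flat/\bar\zeta$. Since $\|Z-Z^\flat\|\lesssim(\log L)^{1/2}$, we may replace $Z$ by $Z^\flat$ in \eqref{res2}. Define
\[
m_A=2\pi\int_0^\infty(1-\theta)\Theta^\flat\,\frac{dr}r,\qquad Y=\frac{m_A}\pi\theta-2\int_{|\zeta|}^\infty(1-\theta)\Theta^\flat\,\frac{dr}r .
\]
Then $m_A\sim2\pi\log A$. The function $Y$ is supported in $r_0\leq|\zeta|\leq2A/L$, with $\|Y\|\lesssim A/L$ and $\db Y=Z^\flat+\frac{m_A}\pi\db\theta$. Therefore
\[
\int Z^\flat f\,dy=m_A\,a_j-\int Y\,\db f\,dy .
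\]
Now $\db f=\db w-\db G$, so \eqref{beta} gives $\|\db f\|_{L^2(\mathcal C\cap\cO)}\lesssim A^{\frac12-k}$. Hence $\iint\varphi_A''\,Y\,\db f=O(A^{-k}L^{-1})$. We have proved that
\[
m_A\int\varphi_A''\,a_j\,ds=4\pi\int\varphi_AE\,ds+o(A^{-k}),
\]
and we conclude by \eqref{E}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}\,\emph{(i)}]
Suppose that $k=1$. By \eqref{f}, $|a_j(s)|\lesssim s^{-1/2}$. So the limit in Proposition~\ref{pr:dip} is zero for every $\varphi$. This forces $e_1=e_2=0$, which contradicts \eqref{E}.
\end{proof}

\section{Non-zero dispersion}
We now have $k\geq2$, and we prove \eqref{disp}.

\subsection{A free wave adapted to the interaction}
For $\omega\in\Sp^1$, set
\[
d_j(\omega)=\gamma_j(1+\ell_j\omega_1),\qquad n_j(\omega)=\gamma_j(\ell_j+\omega_1)-i\iota_j\omega_2,\qquad \mathcal P=\sum_je_j\,d_j^{\,k-2}\,n_j .
\]
In the frame $j$,
\begin{equation}\label{phase}
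t+x\cdot\omega=d_js+\operatorname{Re}(n_j\zeta).
\end{equation}

\begin{claim}\label{cl:P}
The function $\mathcal P$ is not identically zero.
\end{claim}
\begin{proof}
We have $|n_j|=d_j>0$. If $\mathcal P\equiv0$, then $|e_1|d_1^{\,k-1}\equiv|e_2|d_2^{\,k-1}$. Since $(e_1,e_2)\neq(0,0)$ and $k\geq2$, the ratio $d_1/d_2$ is constant on $\Sp^1$. This means that $\ell_1=\ell_2$, a contradiction.
\end{proof}

Fix a non-negative and non-zero function $\Phi\in\mathcal C_c^\infty((1,2))$. Define
\[
\Psi(t,x)=\int_{\Sp^1}\Phi(t+x\cdot\omega)\,\overline{\mathcal P(\omega)}\,d\omega,\qquad \Psi_A(t,x)=A\,\Psi\Big(\frac tA,\frac xA\Big),\qquad \psi_A=\partial_t\Psi_A .
\]
These are smooth free waves, and
\begin{equation}\label{supp}
\operatorname{supp}\Psi_A\subset\{|x|>A-t\}\cap\{|x|>t-2A\},\qquad |D^n\psi_A|\lesssim A^{-n}.
\end{equation}
In polar coordinates, the spatial Fourier transform of $\Psi(t)$ is bounded by $C|\xi|^{-1}\sum_\pm|\widehat\Phi(\pm|\xi|)|$. Hence $D\Psi(t)$ is bounded in $H^1$ uniformly in $t$, and $\|D\Psi_A(t)\|=CA$.

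\subsection{Space asymptotics of the two-soliton}
Let $t_A=A/4$. By \eqref{supp}, the support of $\psi_A(t_A)$ lies in $|x|>3A/4$, far from the solitons. Set
\[
I_A=\int\left(\psi_A\,\partial_tw-w\,\partial_t\psi_A\right)(t_A,x)\,dx .
\]

\begin{lemma}\label{le:I}
As $A\to+\infty$,
\[
I_A=-4\pi\frac{A^{1-k}}{\log A}\left(\int\Phi(\tau)\tau^{-k-1}d\tau\int_{\Sp^1}|\mathcal P|^2+o(1)\right).
\]
\end{lemma}
\begin{proof}
\textbf{The solitons do not contribute.} For $t\leq t_A$, the function $R_j$ is a smooth free wave near the support of $\psi_A$. So $\int(\psi_A\partial_tR_j-R_j\partial_t\psi_A)\,dx$ does not depend on $t\leq t_A$. It tends to $0$ as $t\to-\infty$, because $k_j\geq2$ and so $\|R_j\|_{L^2(|x|>|t|)}+\|\partial_tR_j\|_{L^2(|x|>|t|)}\to0$. We may therefore replace $w$ by $f$ in $I_A$.

Let $\psi_j=\chi_0(|\zeta_j|/(\sigma_1A))\psi_A$ with $\sigma_1$ small, and let $\psi_0=\psi_A-\psi_1-\psi_2$. By \eqref{supp}, $\psi_j$ has compact support in $\Pi_j\cap\{A/3\leq t\leq CA\}$. Moreover, for some $c>0$ and all $t\geq t_A$, the function $\psi_0(t)$ is supported in $\cO_c$.
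\smallbreak

\textbf{Near a soliton.} We apply \eqref{id} with $V=1$ and $\psi=\psi_j$. The right-hand side is $O(A^{1-2k})$ by \eqref{beta}. We replace $\lambda$ by $1-\theta$, using
\[
|\lambda-(1-\theta)|\left(|\partial_sw|+|\db w|\right)\lesssim\beta\left(\jz^{-2}+(1-\theta)|f|^2\right).
\]
By \eqref{f} and \eqref{beta}, this costs $O(A^{-k})$. Next we write $w=R+G+f$. The function $R$ does not contribute. Since $\Box G=0$, the function $G$ contributes $O(A^{-k-1})$. Therefore
\[
\iint(1-\theta)\left(\partial_sf\,\partial_s\psi_j-4\,\db f\,\partial\psi_j\right)=O(A^{-k}).
\]
We integrate by parts. On the support of $\db\theta$, we have $\partial\psi_j=\partial\psi_A(s,0)+O(A^{-2})$. Using \eqref{f}, we find
\begin{equation}\label{near}
\iint(1-\theta_j)f\,\Box\psi_j=4\pi\int a_j(s)\,\partial_{\zeta_j}\psi_A(s,0)\,ds+O(A^{-k}).
\end{equation}

\textbf{Far from the solitons.} On $\cO_c$, we have $\Box f=\Box w$. By \eqref{eqw} and \eqref{f}, $\|\Box f\|_{L^1(\cO_c)}\lesssim t^{-2k}$. We apply Green's formula to $f$ and $\psi_0$ on $[t_A,T]\times\R^2$. The boundary term at time $T$ tends to $0$ as $T\to+\infty$, by \eqref{f} and the uniform bound on $D\Psi_A$ in $H^1$. Thus
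\begin{equation}\label{far}
\iint_{t>t_A}f\,\Box\psi_0=I_A+O(A^{1-2k}).
\end{equation}

\textbf{Conclusion.} The left-hand sides of \eqref{near}, for $j=1,2$, and of \eqref{far} add up to $\iint_{t>t_A}(1-\theta_1-\theta_2)f\,\Box\psi_A=0$. Hence
\[
I_A=-4\pi\sum_j\int a_j(s)\,\partial_{\zeta_j}\psi_A(s,0)\,ds+O(A^{-k}).
\]
By \eqref{phase},
\[
\partial_{\zeta_j}\psi_A(s,0)=\frac1A\varphi_j''\Big(\frac sA\Big),\qquad\text{where}\quad\varphi_j(\tau)=\frac12\int_{\Sp^1}\Phi(d_j\tau)\,d_j^{-2}\,n_j\,\overline{\mathcal P}\,d\omega .
\]
The function $\varphi_j$ belongs to $\mathcal C_c^\infty((0,\infty))$, and
\[
2\int\varphi_j(\tau)\tau^{-k-1}d\tau=\int\Phi(\tau)\tau^{-k-1}d\tau\int_{\Sp^1}d_j^{\,k-2}\,n_j\,\overline{\mathcal P}\,d\omega .
\]
The lemma now follows from Proposition~\ref{pr:dip}.
\end{proof}

\subsection{Cut-off problem}\label{s:cut}
Let $\tilde w$ be the solution of \eqref{eqw} whose data at time $t_A$ are
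\[
(w_0,w_1)=\big(1-\chi_0(8|x|/A-2)\big)(w,\partial_tw)(t_A),
\]
where $\chi_0$ is extended by $1$ to negative arguments. The cut-off vanishes for $|x|\leq3A/8$ and equals $1$ for $|x|\geq A/2$.

\begin{claim}\label{cl:B}
The norm of $(w_0,w_1)$ in $\dot B^1_{2,1}\times\dot B^0_{2,1}$ is $O(A^{-k}\log A)$.
\end{claim}
\begin{proof}
By \eqref{f} and \eqref{hyp}, for some $K'$,
\[
\|w_0\|\lesssim A^{1-k},\qquad \|\nabla w_0\|+\|w_1\|\lesssim A^{-k},\qquad \|(w_0,w_1)\|_{H^2\times H^1}\lesssim A^{K'} .
\]
For $r\geq A$, the local energy inequality and \eqref{f} give
\[
\|Du(t_A)\|_{L^2(|x|>r)}\leq\|Du(r/4)\|_{L^2(|x|>3r/4)}\lesssim r^{-k}.
\]
Summing over dyadic $r$ and using $k\geq2$, we obtain $\|w_1\|_{L^1}\lesssim A^{1-k}$. So the contribution of the dyadic frequency $N$ to the Besov norm is at most $C\min(NA^{1-k},A^{-k},N^{-1}A^{K'})$. Summing over $N$ proves the claim.
\end{proof}

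By Proposition~\ref{pr:small}, $\tilde w$ is global for $A$ large. By finite speed of propagation, it coincides with $w$ in the region $|x|>A/2+|t-t_A|$, wherever $w$ is defined. This provides the extension of $u$ used in Theorem~\ref{th1}, since this region contains $\{t\leq t_A,\ |x|>A-t\}$. By uniqueness, the extensions obtained for different values of $A$ agree. The energy of $\tilde w$ is $O(A^{-2k})$, which gives the upper bound mentioned in the introduction.

\subsection{Channel of energy}
Let $w_{\rm L}$ be the free wave with data $(w_0,w_1)$ at time $t_A$. The integral $\int(\psi_A\partial_tw_{\rm L}-w_{\rm L}\partial_t\psi_A)\,dx$ is conserved, and it equals $I_A$ at time $t_A$. Since $\partial_t\psi_A=\Delta\Psi_A$, we have for all $t$
\[
I_A=\int\left(\partial_t\Psi_A\,\partial_tw_{\rm L}+\nabla\Psi_A\cdot\nabla w_{\rm L}\right)dx .
\]
For $t\leq0$, the support of $\Psi_A(t)$ lies in $|x|>|t|+A$, and $\|D\Psi_A(t)\|=CA$. By Lemma~\ref{le:I} and Claim~\ref{cl:P},
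\[
\|Dw_{\rm L}(t)\|_{L^2(|x|>|t|+A)}\gtrsim\frac{|I_A|}A\gtrsim\frac{A^{-k}}{\log A}\qquad\text{for all }t\leq0 .
\]
On the other hand, Proposition~\ref{pr:small} and Claim~\ref{cl:B} give
\[
\sup_t\|D(\tilde w-w_{\rm L})(t)\|\lesssim A^{-3k}(\log A)^3 .
\]
Finally, $|Du|\geq|D\tilde w|$ in the region $|x|>|t|+A$, $t\leq 0$, because $|\tilde w|\leq1$. This proves \eqref{disp} for $A$ large, and completes the proof of Theorem~\ref{th1}.\qed

\begin{thebibliography}{99}
\bibitem{BP} A.~A. Belavin and A.~M. Polyakov, Metastable states of two-dimensional isotropic ferromagnets, JETP Lett. 22 (1975).
\bibitem{CH} T. Candy and S. Herr, On the division problem for the wave maps equation, Ann. PDE 4 (2018); arXiv:1807.02066.
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, Universality of blow up profile for small blow up solutions to the energy critical wave map equation, Int. Math. Res. Not. (2018).
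\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel and F. Merle, Soliton resolution for critical co-rotational wave maps and radial cubic wave equation, Comm. Math. Phys. 391 (2022).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, Camb. J. Math. 1 (2013).
\bibitem{EL} J. Eells and L. Lemaire, A report on harmonic maps, Bull. London Math. Soc. 10 (1978).
\bibitem{Gr} R. Grinis, Quantization of time-like energy for wave maps into spheres, Comm. Math. Phys. 352 (2017).
\bibitem{JL1} J. Jendrej and A. Lawrie, Two-bubble dynamics for threshold solutions to the wave maps equation, Invent. Math. 213 (2018).
\bibitem{JL2} J. Jendrej and A. Lawrie, Soliton resolution for energy-critical wave maps in the equivariant case, J. Amer. Math. Soc. 38 (2025); arXiv:2106.10738.
\bibitem{LP} P.~D. Lax and R.~S. Phillips, \emph{Scattering theory}, Academic Press, 1967.
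\bibitem{Le} R. Leese, Low-energy scattering of solitons in the $\mathbb CP^1$ model, Nuclear Phys. B 344 (1990).
\bibitem{MM1} Y. Martel and F. Merle, Construction of multi-solitons for the energy-critical wave equation in dimension 5, Arch. Ration. Mech. Anal. 222 (2016).
\bibitem{MM2} Y. Martel and F. Merle, Inelasticity of soliton collisions for the 5D energy critical wave equation, Invent. Math. 214 (2018).
\bibitem{MM3} Y. Martel and F. Merle, Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation, arXiv:2609.09967.
\bibitem{RR} P. Rapha\"el and I. Rodnianski, Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems, Publ. Math. IH\'ES 115 (2012).
\bibitem{Ro} C. Rodriguez, Threshold dynamics for corotational wave maps, Anal. PDE 14 (2021).
\bibitem{SU} J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, Ann. of Math. 113 (1981).
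\bibitem{SS} J. Shatah and M. Struwe, \emph{Geometric wave equations}, Courant Lecture Notes 2, 1998.
\bibitem{ST} J. Sterbenz and D. Tataru, Regularity of wave-maps in dimension $2+1$, Comm. Math. Phys. 298 (2010).
\bibitem{St} M. Struwe, Wave maps, in \emph{Nonlinear partial differential equations in geometry and physics}, Birkh\"auser, 1997.
\bibitem{Ta} D. Tataru, On global existence and scattering for the wave maps equation, Amer. J. Math. 123 (2001).
\bibitem{Wa1} R.~S. Ward, Slowly-moving lumps in the $\mathbb CP^1$ model in $(2+1)$ dimensions, Phys. Lett. B 158 (1985).
\bibitem{Wa2} R.~S. Ward, Soliton solutions in an integrable chiral model in $2+1$ dimensions, J. Math. Phys. 29 (1988).
\end{thebibliography}
\end{document}
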